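# Screenings and Zamolodchikov's $E_8$ conjecture

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

1. Introduction

**Chapter 1. Coset models**

2. The perturbing field
3. Toy examples

**Chapter 2. Witt algebra**

4. Integrals of motion as screening currents
5. The leading term

**Chapter 3. Three points**

6. The Knizhnik–Zamolodchikov connection
7. Singular points

**Chapter 4. The main theorem**

8. Bosonization at generic level
9. End of the proof

## §1. Introduction

In [Z1], [Z2], Zamolodchikov found that the critical Ising model keeps some of its local conservation laws when a magnetic field is turned on. The statement is purely algebraic. Let $L(c,\Delta)$ be the irreducible Virasoro module of central charge $c$ and lowest weight $\Delta$, and let $\sigma$ be the lowest vector of $L(\frac12,\frac1{16})$. Take $Q\in L(\frac12,0)$ of weight $s+1$. The operator $x=\oint Q(z)\,dz$ is a *local integral of motion of spin $s$* if
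$$[x,\sigma(w)]=\frac{\partial\,\sigma(x,w)}{\partial w}\tag{0.1}$$
for some field $\sigma(x,w)$ from $L(\frac12,\frac1{16})$.

By comparing characters, Zamolodchikov obtained solutions for $s=1,7,11,13,17,19$. He conjectured that the list continues with all the integers prime to $30$, that is, with the exponents of $E_8$ modulo its Coxeter number. This conjecture lies behind his prediction of eight particles in the magnetic Ising model. We prove it, and we show that there are no other solutions.

Equation (0.1), with $x$ in the Virasoro algebra or in an affine Lie algebra, is the property of screening operators on which Ginzburg and Schechtman base the paper [GS]. They ask for a general mechanism producing its solutions, the only available source being explicit bosonization.

The Ising model shows where bosonization stops being enough. Feigin and Frenkel [FF1] used it to solve (0.1) in $W$-algebras with a generic parameter. A rational model, however, is a small quotient of a special member of such a family. Solutions can die in the quotient, as the spin $3$ integral does at $c=-22/5$. New solutions can also appear; see 3.2.

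We solve the equation in all unitary diagonal coset models of simply laced type. Let $\mathfrak g$ be a simply laced simple Lie algebra, with Cartan subalgebra $\mathfrak h$ and Coxeter number $h$. Let $\mathfrak h_s\subset\mathfrak h$ be the eigenspace of a Coxeter element with eigenvalue $e^{2\pi is/h}$. Its dimension is the number of exponents of $\mathfrak g$ congruent to $s$ modulo $h$.

For positive integers $k,l$, the coset $\hat{\mathfrak g}_k\times\hat{\mathfrak g}_l/\hat{\mathfrak g}_{k+l}$ has a distinguished primary field $\phi$ of weight $(k+l)/(k+l+h)$. Let $\mathcal I_s(k,l)$ be the space of local integrals of motion of spin $s$ for $\phi$.

**Main Theorem.** *Suppose that $(\mathfrak g,k,l)\neq(\mathfrak{sl}_2,1,1)$. For every $s\ge1$ there is an isomorphism*
$$\mathcal I_s(k,l)\ \xrightarrow{\ \sim\ }\ \mathfrak h_s .$$
*All these integrals of motion commute with each other.*

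*In particular, the magnetic Ising model has exactly one local integral of motion, up to a scalar, of each spin prime to $30$, and none of any other spin.*

The last assertion is the case $(E_8,1,1)$. Other cases are listed in 9.2. The statement is false for the excluded triple.

The proof has two independent halves.

In Chapter 2 we construct the map and prove that it is injective. We adjoin a commuting field $u$ and deform the diagonal Sugawara operators by a term linear in $u$. Every integral of motion then extends canonically to a *screening current* for the deformed Witt algebra. Its term of highest degree in $u$ is forced to be $u^s$ times a Cartan current, and this current is the required element of $\mathfrak h_s$.

In Chapter 3 we produce solutions. Consider the Knizhnik–Zamolodchikov connection of the Kac–Moody algebra $\hat{\mathfrak g}$ itself, for three points on a line. When its parameter equals $h$, it induces a connection on the conserved quantities of the three-point coset. Parallel transport from one collision of two points to another carries integrals of motion from one pair of levels to another. Two such steps lead from the generic $W$-algebra to any rational model.

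The expected list of spins, and its relation to affine Toda theory, go back to [Z1], [Z2], Eguchi–Yang [EY], Hollowood–Mansfield [HM] and Ahn–Bernard–LeClair [ABL]. Individual densities have been computed for low spins; see [IIK] for a recent calculation in type $E_6$. To our knowledge, neither the existence of all the predicted integrals nor the absence of others had been proved for the Ising model.

Besides standard facts, we import two theorems: the generic result of [FF1], and the coset realization of $W$-algebras due to Arakawa, Creutzig and Linshaw [ACL]. They are used only in §8.

Two ideas are borrowed. Lemmas 4.4 and 7.4 are algebraic versions of Zamolodchikov's dimensional argument that first order perturbation theory is exact. The use of three points was suggested by the affine Gaudin models of Feigin–Frenkel [FF2], and by the conjecture of Lacroix, Vicedo and Young [LVY] that their Hamiltonians are hypergeometric integrals. That conjecture is not used.

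Our results concern equation (0.1). We do not construct the massive field theory or its scattering matrix.

# Chapter 1. Coset models

## §2. The perturbing field

**2.1.** The base field is $\mathbb C$. We normalize the invariant form on $\mathfrak g$ so that roots have square length $2$. Let $\theta$ be the highest root, and put $c_\lambda=\frac12(\lambda,\lambda+2\rho)$, so that $c_\theta=h$. A nonzero dominant weight $\lambda$ in the root lattice satisfies $\lambda\ge\theta$. Hence, for dominant $\lambda$ in the root lattice,
$$c_\lambda>h\quad\text{unless}\quad\lambda=0\ \text{ or }\ \lambda=\theta.\tag{a}$$

Fix a Coxeter element $\mathsf c$ of the Weyl group. Put $\zeta=e^{2\pi i/h}$ and $\mathfrak h_s=\ker(\mathsf c-\zeta^s)$. Then $\mathfrak h_s=0$ if $h$ divides $s$, and $\mathfrak h_1$ is spanned by a regular vector $\mu$; see [Ko].

In a vertex algebra we write $\partial$ for the translation operator, $a_{(n)}$ for the modes, and $ab$ for $a_{(-1)}b$. For a graded vertex algebra $C$, the quotient $C/\partial C$ is a Lie algebra with bracket $a_{(0)}b$. Its component of weight $s+1$ is denoted by $\mathcal F_s(C)$. We always assume $s\ge1$.

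**2.2.** Let $L_k(\lambda)$ be the irreducible highest weight $\hat{\mathfrak g}$-module of level $k$ whose top component has highest weight $\lambda$. Thus $L_k=L_k(0)$ is the simple affine vertex algebra.

By a *pair of levels* we mean positive real numbers $k,l$ such that either both are integers, or $K=k+l$ is irrational. In both cases the diagonal action of $\hat{\mathfrak g}$ is completely reducible ([K], [KL]):
$$V:=L_k\otimes L_l=\bigoplus_\lambda A_\lambda\otimes L_K(\lambda).\tag{a}$$
Here $\lambda$ runs over dominant weights in the root lattice, of level at most $K$ in the integral case. The space $A_0$ is the coset vertex algebra, and each $A_\lambda$ is an $A_0$-module.

Let $J_1^X,J_2^X$ $(X\in\mathfrak g)$ be the currents of the two factors, and let $\omega_1,\omega_2$ be their Sugawara vectors. Let $\omega^{\rm d}$ be the Sugawara vector of the diagonal currents. The conformal vector $\omega^A=\omega_1+\omega_2-\omega^{\rm d}$ of $A_0$ satisfies
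$$(K+h)\,\omega^A=l\,\omega_1+k\,\omega_2-J_1J_2,\qquad J_1J_2:=\sum_iJ_1^{X_i}J_2^{X_i},\tag{b}$$
where $\{X_i\}$ is an orthonormal basis of $\mathfrak g$. Put $\partial_A=\omega^A_{(0)}$.

We say that $a\in A_\lambda$ has *depth* $d$ if its tensor product with the top component of $L_K(\lambda)$ has weight $d$ in $V$. The conformal weight of $a$ is then $d-c_\lambda/(K+h)$.

**2.3. Lemma.** (a) *Let $M$ be a module over the span of $L_{-1},L_0,L_1$, with $L_0$ diagonalizable and $L_1$ locally nilpotent. If all weights are irrational, then $L_{-1}$ is injective. If all weights are nonnegative, then its kernel lies in weight $0$.*

(b) *The kernel of $\partial_A$ on $\bigoplus A_\lambda$ is spanned by the vacuum vector $1\in A_0$.*

*Proof.* A weight vector killed by $L_{-1}$ generates a finite-dimensional $\mathfrak{sl}_2$-module. Hence its weight $j$ lies in $\frac12\mathbb Z_{\ge0}$, and $-j$ is also a weight. This gives (a).

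The weights of $A_0$ are nonnegative, and weight $0$ is spanned by $1$. Let $\lambda\ne0$. If $K$ is irrational, so are the weights of $A_\lambda$. In the integral case, a vector of depth $d$ corresponds to the dominant affine weight $\Lambda=K\Lambda_0+\lambda-d\delta<K\Lambda_0$. Its conformal weight is
$$\frac{|K\Lambda_0+\hat\rho|^2-|\Lambda+\hat\rho|^2}{2(K+h)}>0.$$
Now apply (a). ∎

We shall use without comment that a graded torsion-free $\mathbb C[\partial]$-module, bounded below, is free.

**2.4.** The vectors $j^X=lJ_1^X-kJ_2^X$ span the top component of a copy of $L_K(\theta)$. Hence
$$j^X=\phi\otimes X$$
for a vector $\phi\in A_\theta$ of depth $1$. This is the *perturbing field*. It is primary of weight
$$\Delta=\frac K{K+h}.$$

Define $S:A_0\to A_\theta$ by
$$SQ=-\sum_{i\ge0}\frac{(-\partial_A)^i}{i!}\,Q_{(i)}\phi .$$
By skew-symmetry in $V$,

(a) *the component of $j^X_{(0)}Q$ in $A_\theta\otimes\mathfrak g$ is $SQ\otimes X$.*

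It follows that $S$ preserves depth and commutes with $\partial_A$.

**2.5. Definition.** The space $\mathcal I_s(k,l)\subset\mathcal F_s(A_0)$ consists of the classes of vectors $Q$ such that
$$SQ=\partial_A\Theta\quad\text{for some }\Theta\in A_\theta .$$

The condition is equivalent to $Q_{(0)}\phi\in\partial_AA_\theta$, which is equation (0.1) for the field $\phi$. By 2.3, $\Theta$ is determined by $Q$; we call it the *companion* of $Q$. The sum $\bigoplus_s\mathcal I_s(k,l)$ is a Lie subalgebra of $A_0/\partial A_0$. The definition is symmetric in $k$ and $l$.

## §3. Toy examples

**3.1.** Take $Q=\omega^A$. Then $SQ=(\Delta-1)\partial_A\phi$. So $\omega^A\in\mathcal I_1(k,l)$, with companion $(\Delta-1)\phi$. Under the isomorphism of the Main Theorem it will correspond to $\mu\in\mathfrak h_1$; see 4.6.

**3.2.** Take $(\mathfrak g,k,l)=(\mathfrak{sl}_2,1,1)$. Then $A_0$ and $A_\theta$ are the even and odd parts of the algebra of one free fermion $\psi=\phi$. The map $S$ is the odd derivation $\psi_{(0)}$, which kills $\partial^i\psi$ for $i\ge1$. In particular it kills the two vectors of weight $12$
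$$\partial^5\psi\,\partial^6\psi,\qquad \partial\psi\,\partial^2\psi\,\partial^3\psi\,\partial^4\psi .$$
Identify products of $n$ fermions with skew polynomials in $n$ variables, so that $\partial$ is multiplication by the sum of the variables. Neither of our polynomials is divisible by this sum. Hence $\dim\mathcal I_{11}\ge2$, and this triple has to be excluded.

# Chapter 2. Witt algebra

In this chapter $k,l$ are positive integers, and $(h,K)\neq(2,2)$.

## §4. Integrals of motion as screening currents

**4.1.** Let $Z=\mathbb C[u,\partial u,\partial^2u,\dots]$, a commutative vertex algebra. We use two gradings on $V\otimes Z$.

- The *degree* counts the number of factors $\partial^iu$.
- The *weight* extends that of $V$, with $\partial^iu$ of weight $i+1$. Weight spaces are finite-dimensional.

Embed $Z$ in a $\beta\gamma$-system with $\gamma=u$. Let $\omega^Z$ be the conformal vector of that system for which $u$ is primary of conformal dimension $\Delta$. Put
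$$y=u\,j^\mu,\qquad \tau=\omega^{\rm d}+\omega^Z-y,\qquad\mathcal L_n=\tau_{(n+1)}\quad(n\ge-1).$$
The operator $\mathcal L_n$ preserves $V\otimes Z$ and lowers weight by $n$.

**4.2. Lemma.** *On $V\otimes Z$ we have $[\mathcal L_m,\mathcal L_n]=(m-n)\mathcal L_{m+n}$. The operator*
$$D:=\partial-\mathcal L_{-1}=\partial_A+y_{(0)}$$
*commutes with all $\mathcal L_n$.*

*Proof.* Put $\omega'=\omega^{\rm d}+\omega^Z$. With respect to $\omega'$, the vector $y$ is primary of dimension $h/(K+h)+\Delta=1$. Skew-symmetry gives
$$\omega'_{(0)}y+y_{(0)}\omega'=\partial y,\qquad\omega'_{(1)}y=y_{(1)}\omega'=y,$$
and the higher products of $\omega'$ with $y$ vanish. Also $y_{(i)}y\in Z$ for $i\ge0$.

Therefore, modulo $Z$, we have $\tau_{(0)}\tau\equiv\partial\tau$, $\tau_{(1)}\tau\equiv2\tau$, and $\tau_{(i)}\tau\equiv0$ for $i\ge2$. Nonnegative modes of elements of $Z$ vanish on $V\otimes Z$, so the commutator formula gives the first claim. The second follows from
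$$[\partial,\mathcal L_n]=-(n+1)\mathcal L_{n-1}=[\mathcal L_{-1},\mathcal L_n].\qquad∎$$

**4.3.** Let $\Gamma$ be the preimage of the cyclic group $\langle\mathsf c\rangle$ in the normalizer of the maximal torus of the adjoint group. It acts diagonally on $V$. Let it act on $Z$ through $\langle\mathsf c\rangle$, by $\mathsf c\,u=\zeta^{-1}u$. Then $y$ is invariant.

Let $Z_n\subset Z$ be the component of degree $n$, and put
$$U=A_0\ \oplus\ \bigoplus_{n\ge1}(V\otimes Z_n)^\Gamma .$$
This is a vertex subalgebra of $V\otimes Z$, stable under all $\mathcal L_n$.

**4.4. Lemma.** (a) *The eigenvalues of $\mathcal L_0$ on $U$ are nonnegative.*

(b) *For $a\in A_0$ there is a unique $\tilde a\in U$ with $\mathcal L_0\tilde a=0$ and $\tilde a=a+(\text{degree}\ge1)$.*

(c) *For $b\in A_\theta$ there is a unique $\tilde b\in U$ with $\mathcal L_0\tilde b=\tilde b$ and $\tilde b=u\,(b\otimes\mu)+(\text{degree}\ge2)$.*

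(d) *These are all the eigenvectors with eigenvalues $0$ and $1$.*

*Proof.* We have $\mathcal L_0=\omega'_{(1)}-y_{(1)}$. The first term is diagonalizable and preserves degree, while the second raises degree. Thus $\mathcal L_0$ is block triangular on each weight space. It suffices to show that $\omega'_{(1)}$ has nonnegative spectrum on $U$, with eigenspaces $A_0$ and $u\,(A_\theta\otimes\mu)$ for the eigenvalues $0$ and $1$.

It vanishes on $A_0$. On $A_\lambda\otimes L_K(\lambda)\otimes Z_n$, with $n\ge1$, its eigenvalues are the positive numbers
$$\frac{c_\lambda+nK}{K+h}+i,\qquad i\in\mathbb Z_{\ge0}.$$
Such a number equals $1$ only if $i=0$ and $c_\lambda+(n-1)K=h$. By 2.1(a) there are two possibilities.

The first is $\lambda=\theta$, $n=1$. The eigenvector lies in $u\,(A_\theta\otimes\mathfrak g)$, and the $\Gamma$-invariants of this space are $u\,(A_\theta\otimes\mathfrak h_1)$.

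The second is $\lambda=0$, $n=1+h/K$. The eigenvector lies in $u^nA_0$, and invariance requires that $h$ divide $n$. But $1<n\le1+h/2\le h$, and $n=h$ only if $h=K=2$. This case has been excluded. ∎

**4.5. Theorem.** *Let $Q$ represent an element of $\mathcal I_s(k,l)$, with companion $\Theta$. The vector $R=\tilde Q-\tilde\Theta$ has weight $s+1$ and satisfies*
$$\mathcal L_{-1}R=-\partial\tilde\Theta,\qquad\mathcal L_0R=-\tilde\Theta,\qquad\mathcal L_nR=0\quad(n\ge1).\tag{a}$$
*Equivalently, $R$ is a screening current:*
$$[\mathcal L_n,R(w)]=-\frac{\partial}{\partial w}\bigl(w^{n+1}\tilde\Theta(w)\bigr)\qquad(n\ge-1).\tag{b}$$
*The class of $R$ modulo $\partial U$ depends only on the class of $Q$.*

*Proof.* Since $D$ commutes with $\mathcal L_0$, comparison of the terms of lowest degree gives
$$D\tilde a=\widetilde{\partial_Aa}\qquad(a\in A_0\text{ or }a\in A_\theta).\tag{c}$$

For $a\in A_0$, the vector $\mathcal L_{-1}\tilde a$ has eigenvalue $1$. So it is determined by its component in $u\,(A_\theta\otimes\mathfrak g)$. The image of $\omega'_{(0)}$ has no such component. Hence 2.4(a) gives
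$$\mathcal L_{-1}\tilde a=-\widetilde{Sa}.\tag{d}$$

By 4.4(a), $\mathcal L_n\tilde Q=0$ for $n\ge1$, and $\mathcal L_n\tilde\Theta=0$ for $n\ge2$. The vector $\mathcal L_1\tilde\Theta$ has eigenvalue $0$ and no term of degree $0$, so it vanishes too.

By (c) and (d), $\mathcal L_{-1}\tilde Q=-D\tilde\Theta$. Hence
$$\mathcal L_{-1}R=-(D+\mathcal L_{-1})\tilde\Theta=-\partial\tilde\Theta.$$
This proves (a), and (b) follows from the commutator formula.

Finally, if $Q=\partial a$, then $\Theta=Sa$, and $R=D\tilde a+\mathcal L_{-1}\tilde a=\partial\tilde a$. ∎

**4.6. Example.** In the situation of 3.1 one finds, modulo $Z$, that $\tilde Q\equiv\omega^A+\Delta y$ and $\tilde\Theta\equiv(\Delta-1)y$. So $R\equiv\omega^A+u\,j^\mu$.

## §5. The leading term

**5.1.** We now apply to $R$ the vector field $u^{-1}\partial$. Put $Z'=Z[u^{-1}]$ and $\xi=u^{-1}$, and write $f',f^{(i)}$ for the derivatives of $f\in Z'$.

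The operator
$$\mathcal M=\sum_{i\ge0}\frac{\xi^{(i)}}{i!}\,\mathcal L_{i-1}$$
on $V\otimes Z'$ commutes with $\partial$ and preserves $1\otimes Z'$. It therefore acts on
$$\mathcal G=(V\otimes Z')\big/\bigl(\partial(V\otimes Z')+1\otimes Z'\bigr).$$
By 4.5(a), $\mathcal MR=-\partial(\xi\tilde\Theta)$, which is zero in $\mathcal G$.

Since $\xi u=1$, the contribution of $y$ to $\mathcal M$ is $-j^\mu_{(0)}$. Thus
$$\mathcal M=-j^\mu_{(0)}+\Bigl(\mathsf d+\sum_{i\ge0}\frac{\xi^{(i)}}{i!}\,\omega^{\rm d}_{(i)}\Bigr).\tag{a}$$
Here $\mathsf d$ is the derivation of $Z'$ which commutes with $\partial$ and satisfies
$$\mathsf du=\xi u'+\Delta\xi'u=v_0\,\xi u',\qquad v_0:=1-\Delta=\frac h{K+h}.\tag{b}$$
The first term in (a) preserves degree, and the second lowers it by one.

**5.2.** Let $\omega^+$ and $\omega^-$ be the standard conformal vectors of the Heisenberg algebras generated by the currents $J_1^X+J_2^X$ and $j^X$ $(X\in\mathfrak h)$, respectively. Let $\omega_a^{\rm pf}$ be $\omega_a$ minus the conformal vector of the Cartan currents of the $a$-th factor. These are four commuting Virasoro vectors, possibly zero, with sum $\omega_1+\omega_2$.

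Separating the Cartan part of $J_1J_2$ in 2.2(b), we obtain
$$\omega^{\rm d}=\omega^\circ+\frac1{K+h}\sum_\alpha J_1^{e_\alpha}J_2^{e_{-\alpha}},\tag{a}$$
$$\omega^\circ=\frac h{K+h}\,\omega^-+\frac{k+h}{K+h}\,\omega_1^{\rm pf}+\frac{l+h}{K+h}\,\omega_2^{\rm pf}+\omega^+ .\tag{b}$$
In (a), $\alpha$ runs over the roots and $(e_\alpha,e_{-\alpha})=1$. The operator $j^\mu_{(0)}$ kills $\omega^\circ$. On the term labelled by $\alpha$ it has eigenvalue $K\alpha(\mu)$, which is nonzero because $\mu$ is regular.

Collect the terms of (b) with equal coefficients, and write $\omega^\circ=\sum_vv\,\omega^{[v]}$. The smallest coefficient is $v_0$, and $\omega^{[v_0]}=\omega^-$.

The Virasoro algebras of the vectors $\omega^{[v]}$ act unitarily on $V$. Hence $V=\bigoplus_EV_E$, where $E$ runs over the sets of coefficients, and $V_E$ is spanned by the joint eigenvectors whose $\omega^{[v]}$-weight is positive exactly for $v\in E$. We have $V_\varnothing=\mathbb C1$.

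By unitarity, $V_E$ is a free module over the polynomial ring in the operators $\omega^{[v]}_{(0)}$, $v\in E$, and the other operators $\omega^{[v]}_{(0)}$ kill it. Consequently:

(c) *if $|E|\ge2$, then $\omega^\circ_{(0)}$ is injective on $V_E/\partial V_E$;*

(d) *on $V_{\{v\}}$ we have $\omega^\circ_{(0)}=v\partial$, and $\omega^\circ_{(1)}$ is $v$ times the weight.*

**5.3. Lemma.** *Let $f\in Z_n$ be nonzero, and let $w\ge1$, $v\ge v_0$. Suppose that*
$$\mathsf df-v\,\xi f'+v(w-1)\,\xi'f=0.\tag{a}$$
*Then $f$ is a multiple of $u^n$, $w=1$, and either $v=v_0$ or $n=0$.*

*Proof.* Suppose first that $v>v_0$. If $u^{(i)}$, $i\ge1$, is the highest derivative occurring in $f$, then the coefficient of $u^{(i+1)}$ in (a) is
$$(v_0-v)\,\xi\,\frac{\partial f}{\partial u^{(i)}}\neq0.$$
So $f$ is a multiple of $u^n$. Then (a) reads $n(v-v_0)+v(w-1)=0$, whence $n=0$ and $w=1$.

Now let $v=v_0$. We use the generators $\xi^{\pm1},\xi',\xi'',\dots$ of $Z'$. By 5.1(b), $\mathsf d\xi=v_0\xi\xi'$. Hence the derivation $N=v_0^{-1}\mathsf d-\xi\partial$ satisfies
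$$N\xi=0,\qquad N\xi'=(\xi')^2,\qquad N\xi^{(i)}=(i+1)\,\xi'\xi^{(i)}+(\text{terms without }\xi')\quad(i\ge2).$$
Equation (a) becomes $Nf+(w-1)\xi'f=0$.

Consider a monomial $\xi^a\prod_{i\ge1}(\xi^{(i)})^{d_i}$ of $f$ with $d_1$ maximal. The terms of the equation of degree $d_1+1$ in $\xi'$ give
$$d_1+\sum_{i\ge2}(i+1)\,d_i+w-1=0.$$
So $w=1$ and all $d_i$ vanish. In particular the maximal $d_1$ is zero, and the same conclusion applies to every monomial of $f$. ∎

**5.4. Theorem.** *Let $Q$ represent a nonzero element of $\mathcal I_s(k,l)$. Then in $\mathcal G$*
$$R=u^s\,j^{\,p}+(\text{terms of degree}<s),$$
*where $p=p(Q)$ is a nonzero element of $\mathfrak h_s$. Thus $Q\mapsto p(Q)$ is an injective linear map $\mathcal I_s(k,l)\to\mathfrak h_s$.*

*Proof.* Choose homogeneous free generators $r$ of the $\mathbb C[\partial]$-modules $V_E$, $E\ne\varnothing$. By the rule $f\,\partial a\equiv-f'a$, every element of $\mathcal G$ has a unique expression $\sum_rf_r\,r$ with $f_r\in Z'$. Reduction to this form never raises the weight of the factor from $V$. For $R$ all the coefficients lie in $Z$.

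The class of $R$ is nonzero, since its component of degree $0$ is the class of $Q$ in $V/\partial V$. Let $R_n$ be its nonzero component of highest degree $n$. The components of degrees $n$ and $n-1$ of the equation $\mathcal MR=0$ are
$$j^\mu_{(0)}R_n=0,\qquad\Bigl(\mathsf d+\sum_i\frac{\xi^{(i)}}{i!}\,\omega^{\rm d}_{(i)}\Bigr)R_n=j^\mu_{(0)}R_{n-1}.$$
The operator $j^\mu_{(0)}$ is diagonalizable. Project the second equation onto its kernel. By 5.2(a) we get
$$\Bigl(\mathsf d+\sum_{i\ge0}\frac{\xi^{(i)}}{i!}\,\omega^\circ_{(i)}\Bigr)R_n=0.\tag{a}$$

Write $R_n=\sum f_r\,r$, and let $w\ge1$ be the largest weight of a generator that occurs. In (a), generators of weight $w+1$ arise only from $\xi\,\omega^\circ_{(0)}$ applied to the terms of weight $w$. By 5.2(c), every generator of weight $w$ occurring in $R_n$ therefore lies in some $V_{\{v\}}$.

Fix such a generator $r\in V_{\{v\}}$, and compute its coefficient in (a). The operators $\omega^\circ_{(i)}$ with $i\ge2$ lower the weight and do not contribute. The operators $\omega^\circ_{(0)}$ and $\omega^\circ_{(1)}$ preserve each $V_E$. On $V_{\{v\}}$ the former is $v\partial$, so after reduction it produces no new generators. Thus the coefficient is
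$$\mathsf df_r-v\,(\xi f_r)'+vw\,\xi'f_r .$$
This is the left side of 5.3(a). Hence $w=1$, and $f_r$ is a multiple of $u^n$.

Since $R$ has weight $s+1$, we get $n=s\ge1$, and so $v=v_0$. A vector of weight $1$ in $V_{\{v_0\}}$ is a current commuting with the diagonal Cartan currents, so it has the form $j^X$ with $X\in\mathfrak h$. Therefore $R_n=u^sj^{\,p}$ with $0\ne p\in\mathfrak h$. Invariance under $\Gamma$ gives $\mathsf c\,p=\zeta^sp$. ∎

**5.5. Corollary.** *The Lie algebra $\bigoplus_s\mathcal I_s(k,l)$ is abelian.*

*Proof.* Let $Q_1,Q_2$ be integrals of motion of spins $s_1,s_2$, with companions $\Theta_i$ and screening currents $R^1,R^2$. By 4.5(b), the operator $R^1_{(0)}$ commutes with all $\mathcal L_n$, and hence with $D$. It preserves $U$, and its part of degree $0$ is $Q_{1(0)}$. By 4.4,
$$R^1_{(0)}\tilde Q_2=\widetilde{Q_{1(0)}Q_2},\qquad R^1_{(0)}\tilde\Theta_2=\widetilde{Q_{1(0)}\Theta_2}.$$
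Applying $R^1_{(0)}$ to $\mathcal L_{-1}\tilde Q_2=-D\tilde\Theta_2$, we see that $Q_{1(0)}\Theta_2$ is the companion of $Q_{1(0)}Q_2$. So the screening current attached to $Q_{1(0)}Q_2$ is $R^1_{(0)}R^2$.

The bracket descends to $\mathcal G$. By 5.4, the component of $R^1_{(0)}R^2$ of degree $s_1+s_2$ is the class of
$$(u^{s_1}j^{\,p(Q_1)})_{(0)}\,(u^{s_2}j^{\,p(Q_2)}).$$
This vector lies in $1\otimes Z$, because $\mathfrak h$ is abelian. By 5.4 again, the class of $Q_{1(0)}Q_2$ is zero. ∎

# Chapter 3. Three points

In this chapter $k_0,k_1,k_2$ are positive real numbers, two of them integers and one irrational. Any two of them form a pair of levels in the sense of 2.2.

## §6. The Knizhnik–Zamolodchikov connection

**6.1.** Let $C$ be the commutant of the diagonal currents in $L_{k_0}\otimes L_{k_1}\otimes L_{k_2}$, and let $\omega$ be its conformal vector. Write $C_d$ for its component of weight $d$. We have $C_0=\mathbb C1$ and $C_1=0$. By 2.3(a), $\partial$ is injective in positive weights.

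Put
$$\kappa=k_0+k_1+k_2+h,\qquad\kappa_{ab}=k_a+k_b+h,\qquad\omega_{ab}=k_b\,\omega_a+k_a\,\omega_b-J_aJ_b\in C_2 .$$
By 2.2(b), $\omega_{ab}/\kappa_{ab}$ is the coset conformal vector of the pair $\{a,b\}$. The same computation for three factors gives
$$\omega_{01}+\omega_{02}+\omega_{12}=\kappa\,\omega.\tag{a}$$

Since $C_1=0$, skew-symmetry shows that the product $\alpha\cdot\beta=\alpha_{(1)}\beta$ on $C_2$ is commutative, and that $\alpha_{(0)}\alpha=\frac12\partial(\alpha\cdot\alpha)$. Hence
$$[\alpha_{(1)},\alpha_{(0)}]=\tfrac12(\alpha\cdot\alpha)_{(0)}\qquad(\alpha\in C_2).\tag{b}$$

**6.2. Lemma.** *If $\{a,b,c\}=\{0,1,2\}$, then*
$$\omega_{ab}\cdot\omega_{ab}=2\kappa_{ab}\,\omega_{ab},\qquad\omega_{ab}\cdot\omega_{ac}=k_c\,\omega_{ab}+k_b\,\omega_{ac}-k_a\,\omega_{bc}.$$

*Proof.* The first formula holds because $\omega_{ab}/\kappa_{ab}$ is a Virasoro vector. Since $\omega\cdot\omega_{ab}=2\omega_{ab}$, formula 6.1(a) gives
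$$\omega_{ab}\cdot(\omega_{ac}+\omega_{bc})=2k_c\,\omega_{ab}.$$
These are three linear equations for the three mixed products, and the second formula is their solution. ∎

**6.3.** Place the factors $0,1,2$ at the points $1,0,t$ of the line. Put
$$\eta(t)=\frac{\omega_{12}}t+\frac{\omega_{02}}{t-1},\qquad\nabla=h\frac d{dt}+\eta(t)_{(1)},\qquad H=\eta(t)_{(0)}.$$

The operator $-(\omega_{ab})_{(1)}$ is the Casimir tensor of the Kac–Moody algebra $\hat{\mathfrak g}$, acting in the factors $a,b$. So $\nabla$ is the Knizhnik–Zamolodchikov connection of $\hat{\mathfrak g}$ (cf. [SV]), with parameter $h$. The next statement is the reason for choosing this value.

**6.4. Proposition.** *We have $[\nabla,\partial]=H$ and $[\nabla,H]=f_1H+f_2\,\partial$, where*
$$f_1=\frac{k_1+k_2}t+\frac{k_0+k_2}{t-1},\qquad f_2=-\frac{k_2\,\kappa}{t(t-1)} .$$

*Proof.* The first formula is the identity $[\partial,\eta_{(1)}]=-\eta_{(0)}$. By 6.1(b), $[\nabla,H]$ is the zero mode of $h\,d\eta/dt+\frac12\eta\cdot\eta$. By 6.2 this vector equals
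$$\frac{(k_1+k_2)\,\omega_{12}}{t^2}+\frac{(k_0+k_2)\,\omega_{02}}{(t-1)^2}+\frac{k_0\,\omega_{12}+k_1\,\omega_{02}-k_2\,\omega_{01}}{t(t-1)} .$$
Eliminating $\omega_{01}$ by 6.1(a), we get $f_1\eta+f_2\,\omega$. ∎

**6.5.** Fix $s$. The operator $H$ induces a map $\mathcal F_s(C)\to\mathcal F_{s+1}(C)$, rational in $t$. Its generic kernel defines a subbundle $\mathcal K$ of the trivial bundle on $\mathbb P^1$ with fibre $\mathcal F_s(C)$.

Away from $0,1,\infty$, a section of $\mathcal K$ is represented by a holomorphic function $P(t)\in C_{s+1}$ with $HP=\partial P^*$. The function $P^*$ is determined by $P$ and is holomorphic.

**6.6. Lemma.** *The formula $\widehat\nabla P=\nabla P-P^*$ defines a connection $h^{-1}\widehat\nabla$ on $\mathcal K$ over $\mathbb P^1\setminus\{0,1,\infty\}$.*

*Proof.* If $P=\partial Y$, then $P^*=HY$, and $\widehat\nabla P=\partial\nabla Y$. So $\widehat\nabla$ is well defined modulo $\partial$.

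Applying $\nabla$ to $HP=\partial P^*$ and using 6.4, we obtain
$$H(\nabla P-P^*+f_1P)=\partial(\nabla P^*-f_2P).$$
Hence $\widehat\nabla P$ is again a section of $\mathcal K$. ∎

## §7. Singular points

**7.1.** At the three singular points we use a local coordinate $q$, an ordering $(a,b,c)$ of the factors, and a number $\epsilon$, as follows.

| point | $q$ | $(a,b,c)$ | $\epsilon$ |
|---|---|---|---|
| $t=0$ | $t$ | $(1,2,0)$ | $0$ |
| $t=1$ | $t-1$ | $(0,2,1)$ | $0$ |
| $t=\infty$ | $1/t$ | $(1,0,2)$ | $1$ |

In each case, using 6.1(a) at infinity,
$$\eta\,dt=\bigl(\chi(q)-\epsilon\kappa\,\omega\bigr)\frac{dq}q,\qquad\chi(q)=\omega_{ab}\pm q\,\omega_{bc}+O(q^2).\tag{a}$$

Put $\mathcal E=hq\,\frac d{dq}+\chi_{(1)}$. Near $q=0$ the bundle $\mathcal K$ is the kernel of $\chi_{(0)}$ modulo $\partial$. Flat sections are the solutions of
$$\mathcal EP-\partial^{-1}\chi_{(0)}P-\epsilon\kappa s\,P\equiv0\pmod\partial.\tag{b}$$
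So the connection has a simple pole.

**7.2.** Apply the decomposition 2.2(a) to the pair $\{a,b\}$. It gives
$$C=\bigoplus_\lambda A_\lambda\otimes B_\lambda,$$
where $B_\lambda\subset L_{k_a+k_b}(\lambda)\otimes L_{k_c}$ is the space of vectors killed by the nonnegative modes of the diagonal currents. We grade $B_\lambda$ by the depth below the tensor product of the top components.

The operator $\partial_B=\partial-\partial_A$ acts on the spaces $B_\lambda$. All conformal weights in $\bigoplus B_\lambda$, except that of the vacuum, are positive. By 2.3, the kernel of $\partial_B$ on this sum is spanned by the vacuum, just as for $\partial_A$.

So $C$ is the direct sum of $\mathbb C1$, the positive weight parts of $A_0\otimes1$ and $1\otimes B_0$, and a free $\mathbb C[\partial_A,\partial_B]$-module. Therefore

(a) *the kernel of $\partial_A$ on $\mathcal F_s(C)$ is $\mathcal F_s(A_0)\oplus\mathcal F_s(B_0)$.*

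Define $\operatorname{pr}:C\to A_\theta$ as follows. Take the component in $A_\theta\otimes\mathfrak g\otimes\mathfrak g$, where the first copy of $\mathfrak g$ is the top of $L_{k_a+k_b}(\theta)$ and the second is the weight one space of $L_{k_c}$. Then contract the two copies by the invariant form. We have
$$\operatorname{pr}\partial_A=\partial_A\operatorname{pr},\qquad\operatorname{pr}\partial_B=0,\qquad\operatorname{pr}\bigl((\omega_{bc})_{(0)}Q\bigr)=\gamma\,SQ\quad(Q\in A_0),\tag{b}$$
with a constant $\gamma\neq0$.

The first two identities are clear. For the third, the only part of $(\omega_{bc})_{(0)}Q$ of weight one in $L_{k_c}$ is
$$-\sum_i(J_b^{X_i})_{(0)}Q\otimes J_c^{X_i}.$$
Now $J_b^X$ equals $\pm j^X/(k_a+k_b)$ modulo a diagonal current, so 2.4(a) applies. In the same way, $\operatorname{pr}\omega_{bc}=\gamma\phi$.

We also need the beginning of the spaces $B_\lambda$:

(c) *in depth $0$ the sum $\bigoplus B_\lambda$ is $\mathbb C1$; in depth $1$ it is a line in $B_\theta$, on which the contraction is nonzero.*

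Indeed, $L_{k_a+k_b}(\lambda)$ has no singular vectors below the top. So a vector of depth one in $B_\lambda$ is determined by its component in $(\text{top})\otimes\mathfrak g$. That component is $\mathfrak g$-invariant, which forces $\lambda=\theta$ and determines it up to a scalar. Such a vector exists because $\operatorname{pr}\omega_{bc}\ne0$.

**7.3. Lemma.** *The fibre of $\mathcal K$ at $q=0$ is a direct sum $\mathcal K_A\oplus\mathcal K_B$, where*
$$\mathcal K_A\subset\mathcal I_s(k_a,k_b),\qquad\mathcal K_B\subset\mathcal F_s(B_0).$$
*The residue of the connection is $s(\kappa_{ab}-\epsilon\kappa)/h$ on $\mathcal K_A$, and $-\epsilon\kappa s/h$ on $\mathcal K_B$.*

*Proof.* Since $\chi(0)_{(0)}=\kappa_{ab}\partial_A$, the fibre lies in the space 7.2(a). Suppose that a section $P$ has value $Q+Q'$ at $q=0$, with $Q\in A_0$ and $Q'\in B_0$. Then the value of $\mathcal EP-\partial^{-1}\chi_{(0)}P$ at $q=0$ is
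$$\kappa_{ab}(s+1)Q-\kappa_{ab}Q=s\kappa_{ab}Q .$$
This computes the residue. The residue preserves the fibre, so the fibre splits as claimed.

Now let $P=Q+qP_1+\cdots$, with $Q\in A_0$. The coefficient of $q$ in $\chi_{(0)}P$ gives
$$\kappa_{ab}\,\partial_AP_1\pm(\omega_{bc})_{(0)}Q\in\partial C .$$
Applying $\operatorname{pr}$ and using 7.2(b), we get $SQ\in\partial_AA_\theta$. ∎

**7.4. Lemma.** *If $k_a+k_b$ is irrational, then $\mathcal K_A=\mathcal I_s(k_a,k_b)$.*

*Proof.* We may work with formal series in $q$, since completion does not change the fibre of $\mathcal K$.

Consider the $\mathbb C[[q]]$-span of the operators $\partial$ and $\chi_{(0)}$. At $q=0$ they span the same plane as the independent operators $\partial_A,\partial_B$. By 6.4, the commutator of $\mathcal E$ with either operator is a combination of the two with meromorphic coefficients. These commutators have no pole at $q=0$, so neither do the coefficients. Thus $\operatorname{ad}\mathcal E$ acts on the span.

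Its residue has eigenvalue $\kappa_{ab}$ on $\partial_A$ and $0$ on $\partial_B$. Since $\kappa_{ab}\notin h\mathbb Z$, the span has a basis
$$D_A=\partial_A+O(q),\qquad D_B=\partial_B+O(q),$$
with
$$[\mathcal E,D_A]=\kappa_{ab}D_A,\qquad[\mathcal E,D_B]=0 .$$

Next, $\mathcal E$ is triangular for the $q$-adic filtration of $C[[q]]$. On $q^nA_\lambda\otimes B_\lambda$, in depth $d'$ of $A_\lambda$, its diagonal entry is
$$hn+\kappa_{ab}d'-c_\lambda .$$
By irrationality, this equals $\kappa_{ab}d$, for an integer $d$, only when $d'=d$ and $c_\lambda=hn$. Together with 7.2(c), this describes the eigenvectors of $\mathcal E$ with eigenvalue $\kappa_{ab}d$:

(a) those in $C_d[[q]]$ correspond bijectively, by the constant term, to the vectors of weight $d$ in $A_0$;

(b) those in $C_{d+1}[[q]]$ are divisible by $q$, and correspond bijectively, by $\operatorname{pr}$ of the coefficient of $q$, to the vectors of depth $d$ in $A_\theta$.

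Denote the inverses of these bijections by a hat. Let $Q$ be an integral of motion with companion $\Theta$. Then $\hat Q,\hat\Theta\in C_{s+1}[[q]]$, and both $D_B\hat Q$ and $D_A\hat\Theta$ are eigenvectors of type (b), with $d=s+1$.

The second corresponds to $\partial_A\Theta=SQ$. The coefficient of $q$ in $D_B$ is a linear combination of $\partial_A$, $\partial_B$ and $(\omega_{bc})_{(0)}$. So, by 7.2(b), the first corresponds to $\gamma'SQ$ for some constant $\gamma'$. Hence
$$D_B\hat Q=\gamma'D_A\hat\Theta .$$
Expressing $D_A,D_B$ through $\chi_{(0)}$ and $\partial$, this takes the form $\chi_{(0)}P\in\partial C[[q]]$, with $P=Q+O(q)$. ∎

**7.5. Theorem.** *Suppose that $k_0+k_1$ is irrational and $sk_0/h\notin\mathbb Z$. Then there is an injective linear map*
$$\mathcal I_s(k_0,k_1)\hookrightarrow\mathcal I_s(k_1,k_2).$$

*Proof.* First consider one of the points $t=0,1$. By 7.3 the residue there is diagonalizable, and its eigenvalues lie in $\{\nu_{ab},0\}$, where $\nu_{ab}=s\kappa_{ab}/h>0$. The Frobenius method gives the following facts.

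- For every flat section $P$, the limit of $q^{\nu_{ab}}P$ as $q\to0$ in a sector exists and lies in $\mathcal K_A$.
- Local monodromy multiplies this limit by $e^{-2\pi i\nu_{ab}}$.
- The limit is zero exactly when $P$ is holomorphic at $q=0$.

These facts hold also for integral $\nu_{ab}$. Indeed, the exponents are $-\nu_{ab}$ and $0$, and the solutions with the larger exponent $0$ contain no logarithms.

At infinity the two eigenvalues of the residue differ by the irrational number $s\kappa_{01}/h$. The eigenvalue on $\mathcal K_A$ is $-sk_2/h$. By 7.4, each $Q\in\mathcal I_s(k_0,k_1)$ therefore determines a flat section
$$P(t)=t^{-sk_2/h}\bigl(Q+P_1t^{-1}+P_2t^{-2}+\cdots\bigr)$$
near infinity. Continue it to the upper half plane, and send $Q$ to
$$\lim_{t\to0}t^{\nu_{12}}P(t).$$
By 7.3 this limit belongs to $\mathcal I_s(k_1,k_2)$.

Suppose that it is zero. Then $P$ is holomorphic at $0$. So the monodromy around $1$ acts on $P$ as a large positive loop does, namely by the scalar $e^{-2\pi isk_2/h}$.

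If the limit of $(t-1)^{\nu_{02}}P$ at $1$ were nonzero, this scalar would equal $e^{-2\pi i\nu_{02}}$. That is impossible, because
$$\nu_{02}-sk_2/h=s+sk_0/h\notin\mathbb Z .$$
Hence $P$ is holomorphic at $1$ as well.

Thus $P$ is an entire function with values in $\mathcal F_s(C)$. It tends to zero at infinity, since $k_2>0$. So $P=0$, and $Q=0$. ∎

# Chapter 4. The main theorem

## §8. Bosonization at generic level

**8.1.** Let $\pi_0$ be the Heisenberg vertex algebra of $\mathfrak h$, and let $\pi_\lambda$ be its Fock module with lowest vector $e^\lambda$. Let $\beta^2$ be transcendental. The principal $W$-algebra $W_\beta\subset\pi_0$ is the joint kernel of the screening operators $\oint e^{\beta\alpha_i}(z)\,dz$, where the $\alpha_i$ are the simple roots. We use two known results.

(a) (Feigin–Frenkel [FF1].) *The integrals of motion of the affine Toda theory with exponentials $e^{\beta\alpha_i}$, $e^{-\beta\theta}$ have densities in $W_\beta$. Their spins are the exponents of $\mathfrak g$ modulo $h$, with multiplicities. Thus there are $\dim\mathfrak h_s$ linearly independent classes $Q\in\mathcal F_s(W_\beta)$ such that*
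$$Q_{(0)}e^{-\beta\theta}\in\partial\,\pi_{-\beta\theta}.$$

This is proved in [FF1] for generic $\beta$. In each weight the conditions are linear equations over $\mathbb Q(\beta)$, so every transcendental value is generic.

(b) (Arakawa–Creutzig–Linshaw [ACL].) *Let $x$ be transcendental, and let $\beta^2=(x+h)/(x+h+1)$. For the levels $(x,1)$ one has $A_0\cong W_\beta$. Under this isomorphism, $A_\theta$ is the irreducible highest weight module with the same highest weight as the vector $e^{-\beta\theta}$.*

As a check on normalizations, the conformal weight of $e^{-\beta\theta}$ is
$$1-h(1-\beta^2)=\frac{x+1}{x+1+h},$$
in agreement with 2.4.

**8.2. Lemma.** *If $x>0$ is transcendental, then $\dim\mathcal I_s(x,1)\ge\dim\mathfrak h_s$.*

*Proof.* Let $M\subset\pi_{-\beta\theta}$ be the $W_\beta$-submodule generated by $e^{-\beta\theta}$. The weights of $\pi_{-\beta\theta}/M$ are irrational. By 2.3(a), $M\cap\partial\pi_{-\beta\theta}=\partial M$. So the classes in 8.1(a) satisfy $Q_{(0)}e^{-\beta\theta}\in\partial M$.

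By 8.1(b) there is a surjection $M\to A_\theta$ sending $e^{-\beta\theta}$ to $\phi$. Hence $Q_{(0)}\phi\in\partial_AA_\theta$. ∎

## §9. End of the proof

**9.1. Proof of the Main Theorem.** Theorem 5.4 gives an injection $\mathcal I_s(k,l)\to\mathfrak h_s$, and Corollary 5.5 gives commutativity. It remains to bound the dimension from below. We may assume that $\mathfrak h_s\neq0$, so that $s/h\notin\mathbb Z$.

Choose a transcendental $x>0$. Theorem 7.5 applies to the triple $(k_0,k_1,k_2)=(1,x,k)$, because $s/h\notin\mathbb Z$. It also applies to the triple $(x,k,l)$, because $sx/h$ is irrational. We obtain injections
$$\mathcal I_s(1,x)\hookrightarrow\mathcal I_s(x,k)\hookrightarrow\mathcal I_s(k,l)\hookrightarrow\mathfrak h_s .$$
By 8.2 all of them are isomorphisms.

Finally, take $\mathfrak g=E_8$ and $k=l=1$. Then $h=30$, and the exponents are the eight integers between $1$ and $29$ that are prime to $30$. The coset has central charge $16-2\cdot248/32=\frac12$, and $\Delta=\frac1{16}$.

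The spaces $A_\lambda$ are unitary Virasoro modules [GKO], so they are direct sums of copies of $L(\frac12,0)$, $L(\frac12,\frac12)$ and $L(\frac12,\frac1{16})$. The weights of $A_0$ lie in $\mathbb Z$, and those of $A_\theta$ lie in $\frac1{16}+\mathbb Z$. In both spaces the lowest weight has multiplicity one. Hence
$$A_0=L(\tfrac12,0),\qquad A_\theta=L(\tfrac12,\tfrac1{16}),\qquad\phi=\sigma .\qquad∎$$

**9.2. Examples.** In each of the following models, the Main Theorem gives one integral of motion for every listed spin, and no others.

| $(\mathfrak g,k,l)$ | model | $\Delta$ | spins |
|---|---|---|---|
| $(E_8,1,1)$ | Ising, $c=\frac12$ | $\frac1{16}$ | $1,7,11,13,17,19,23,29 \pmod{30}$ |
| $(E_7,1,1)$ | tricritical Ising, $c=\frac7{10}$ | $\frac1{10}$ | $1,5,7,9,11,13,17\pmod{18}$ |
| $(E_6,1,1)$ | tricritical Potts, $c=\frac67$ | $\frac17$ | $1,4,5,7,8,11\pmod{12}$ |
| $(\mathfrak{sl}_N,1,1)$, $N\ge3$ | $\mathbb Z_N$ parafermions | $\frac2{N+2}$ | all $s$ not divisible by $N$ |
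| $(\mathfrak{sl}_2,k,1)$, $k\ge2$ | minimal model $(k+2,k+3)$, field $\phi_{1,3}$ | $\frac{k+1}{k+3}$ | all odd $s$ |
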